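\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fc}{\mathcal{F}}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\large\textbf{LOCAL BOUNDEDNESS AND TRAJECTORY ATTRACTORS FOR FINITE ENERGY SOLUTIONS OF ISENTROPIC GAS DYNAMICS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that finite energy entropy solutions of the isentropic Euler equations are locally bounded, for positive times, at every point having gas on both sides. The result covers plane, nozzle and spherically symmetric flows and every adiabatic exponent $\gamma>1$. Vacuum and unbounded data of any size are allowed. For spherically symmetric flows including the centre, the amplitude can blow up only at the centre, apart from countably many times at which an edge of the gas jumps. The proof is a De Giorgi iteration in which the Lagrangian mass plays the role of time. We also obtain dissipative estimates from the energy space into $L^\infty$ and, for a closed duct, a trajectory attractor made of bounded solutions.
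\end{abstract}

\tableofcontents

\section{Introduction}

This paper is devoted to pointwise bounds for the weak solutions of the PDE system
\begin{align}
&(A\rho)_t+(A\rho u)_x=0,\label{sy1}\\
&(A\rho u)_t+(A\rho u^2)_x+A\,p(\rho)_x=A\rho f,\label{sy2}
\end{align}
in $(0,T)\times I$, where $I\subset\R$ is an open interval and $0<T\le\infty$.

The two equations express the balance of mass and of momentum for a gas of density $\rho\ge0$ and velocity $u$, subject to a body force $f$. The pressure is
$$p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \gamma>1,\qquad\theta:=\frac{\gamma-1}{2},$$
so that the Riemann invariants are $u\pm\rho^\theta$. The function $A(x)>0$ is the cross-section of the duct containing the gas. Plane flows correspond to $A\equiv1$. Spherically symmetric flows in $\R^d$ correspond to $A=x^{d-1}$ and $I=(0,\infty)$.

There are two existence theories for large data. The first was developed by DiPerna \cite{DP}, Ding, Chen and Luo \cite{DCL}, and Lions, Perthame, Tadmor and Souganidis \cite{LPT,LPS}. It rests on invariant regions, which propagate a bound imposed on the data. Under spherical symmetry it applies outside a ball \cite{CG,Ts1} or to special outgoing data \cite{Ch}. It cannot include the centre in general, since the amplitude does blow up there \cite{Gu,MRRS}. This led LeFloch and Westdickenberg \cite{LW}, and then Chen and Perepelitsa \cite{CP2} and Chen and Schrecker \cite{CS}, to a second theory, in which only the energy is assumed finite. It yields global solutions including the centre, but gives only integral bounds on them.

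As far as we know, it has remained open whether these solutions are locally bounded. For plane flows, the question is whether a singularity of the data can persist or reappear. For spherical flows, it is whether a blow-up at the centre can spread to positive radii. These are the questions answered here.

Our construction of the attractor in Section~\ref{duct} parallels the approach of Frigeri and Rocca \cite{FR} to a liquid crystal system without uniqueness, which builds on the theory of Chepyzhov and Vishik \cite{CV}. One considers all the trajectories that satisfy an integrated energy inequality, measures them by a quantity dictated by the nonlinearity, and derives a dissipative estimate from that inequality alone. A compact absorbing set then gives a trajectory attractor, even if the trajectory space is not known to be closed. Here the entropy inequalities take the place of the energy inequality, and $|u|+\rho^\theta$ is the measure of size. The dissipative estimate follows from a regularity theorem.

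We prove results of two kinds. The first kind is local. Theorem~\ref{main} bounds $u+\rho^\theta$ at a point in terms of the energy and of the mass lying to its left. Theorem~\ref{sing} and Corollary~\ref{radial} locate the possible singularities. The second kind is uniform in time. For instance, every plane flow whose energy relative to the state $(\bar\rho,0)$ stays below $E_0$ satisfies
$$|u|+\rho^\theta\le C(\gamma)\Big(\bar\rho^{\,\theta}+\frac{E_0}{\bar\rho^{\,\gamma}\,t}\Big)$$
(Theorem~\ref{diss}). In a closed duct a similar estimate gives the attractor (Theorem~\ref{attr}).

The mechanism is the following. In the kinetic description of \cite{LPT}, a state with large $u+\rho^\theta$ contains fast particles. To reach a given point they must cross the mass on its left. Their flux through the mass is controlled by their mutual interactions, and these are quadratic in the flux. This gives a superlinear recursion on shrinking intervals of the mass coordinate.

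The iteration goes back to De Giorgi \cite{DG}. It was brought to scalar conservation laws by Silvestre \cite{Si}, and smoothing for unbounded scalar data is due to Serre and Silvestre \cite{SS}. Lemma~\ref{inter} is the classical interaction estimate of Bony and Varadhan (see \cite{Bo,GP}), and the first step of Lemma~\ref{integ} is a case of Serre's compensated integrability \cite{Se}. The closest works on systems are those of Golding \cite{Go}, who uses De Giorgi's method for $\gamma=3$, and of Ancona, Marconi and Talamini \cite{AMT,Ta}, who use interaction functionals for $2\times2$ systems. They assume that the solution is bounded. So do Tsuge \cite{Ts2} and Lu, Sawada and Tsuge \cite{LST}, who obtain decay estimates and attracting regions for solutions constructed from bounded data.

Two limitations should be noted. We use the entropy inequalities for a whole family of convex entropies. These hold for the solutions of \cite{LW,CP2,CS}, but we do not claim them for the Navier--Stokes limits of \cite{CP1}. Also, we do not decide whether the exceptional times in Corollary~\ref{radial} really occur.

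\paragraph{Plan of the paper.}
Section~\ref{gen} deals with a general cross-section. Subsection~\ref{preli} fixes the class of solutions and proves three lemmas, Subsection~\ref{point} contains the main estimate, and Subsection~\ref{singset} describes the singular set. Section~\ref{sph} treats plane and spherically symmetric flows. The trajectory attractor is constructed in Section~\ref{duct}.

\section{The case of a general cross-section}\label{gen}

Throughout this section $A\in W^{1,\infty}_{loc}(I)$ is positive and $f\in L^\infty_{loc}((0,T)\times I)$.

\subsection{Notation and preliminaries}\label{preli}

We set $u=0$ where $\rho=0$, and
$$r:=\rho^\theta,\qquad N:=|u|+r,\qquad\lambda:=\frac{1-\theta}{2\theta}>-\frac12 .$$
Note that $\rho^2r^2=\rho^{\gamma+1}$, and that $\rho N^2$ is comparable to the energy density.

Let $\pi$ be the probability measure $c_\lambda(1-s^2)^\lambda ds$ on $(-1,1)$, and put $\xi:=u+rs$, $\xi':=u+rs'$. We write $\av{\cdot}$ for the integral against $\pi(ds)$ and $\avv{\cdot}$ for the integral against $\pi(ds)\pi(ds')$. For $0<\alpha\le1$ we have
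\begin{equation}\label{pi}
\pi((1-\alpha,1))\le C\alpha^{\lambda+1},\qquad
\avv{(s-s')^2\one_{\{s,s'>1-\alpha\}}}\ge c\,\alpha^{2\lambda+4}.
\end{equation}

Let $\Fc$ be the space of the functions $\psi\in C^2(\R)$ such that $\psi''$ has compact support. For $\psi\in\Fc$, the weak entropy pair of \cite{LPT} and the corresponding source are
\begin{align*}
&\eta^\psi:=\rho\av{\psi(\xi)},\qquad q^\psi:=\rho\av{(u+\theta rs)\psi(\xi)},\qquad V^\psi:=A\,(\eta^\psi,q^\psi),\\
&S^\psi:=A\rho f\av{\psi'(\xi)}+\theta A'\rho r\av{s(\psi(\xi)-u\psi'(\xi))}.
\end{align*}
Divergences and gradients are taken in $(t,x)$, and $\|\cdot\|_{\mathcal M}$ is the total variation norm.

\begin{defn}\label{sol}
A pair $(\rho,u)$ of measurable functions, with $\rho\ge0$, is a finite energy entropy solution if $\rho N^2\in L^\infty_{loc}((0,T);L^1_{loc}(I))$ and
\begin{equation}\label{ei}
\dv V^\psi\le S^\psi\quad\mbox{in }\mathcal D'((0,T)\times I),\qquad\mbox{for every convex }\psi\in\Fc .
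\end{equation}
\end{defn}

\begin{oss}
All the terms in \eqref{ei} are locally bounded by $C\rho(1+N^2)$. The choices $\psi=\pm1,\pm\xi$ give \eqref{sy1}--\eqref{sy2}. In the variables $(\rho,\mathsf m)=(\rho,\rho u)$ and for $f=0$, inequality \eqref{ei} reads
$$(A\eta)_t+(Aq)_x+A'\Big(\mathsf m\,\eta_\rho+\frac{\mathsf m^2}{\rho}\eta_{\mathsf m}-q\Big)\le0 .$$
This is the usual entropy condition of the finite energy theory, which is imposed there for all convex $\psi$ of subquadratic growth. We need it only for linear growth. The class is invariant under the reflection $(x,u,f)\mapsto(-x,-u,-f)$.
\end{oss}

An integration by parts in $s$ and a symmetrization in $(s,s')$ give, respectively,
\begin{align}
&q^\psi-u\eta^\psi=\theta\rho r\av{s\psi},\qquad \av{s\psi}=\frac{r}{2\lambda+2}\av{(1-s^2)\psi'},\label{flux}\\
&\det(V^\varphi,V^{\xi\varphi})=\frac\theta2A^2\rho^2\avv{(\xi-\xi')^2\varphi(\xi)\varphi(\xi')}.\label{det}
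\end{align}
In particular $0\le\av{s\psi}\le r\av{\psi'}$ when $\psi$ is nondecreasing.

Every $\psi\in\Fc$ can be decomposed as
\begin{equation}\label{dec}
\psi=\psi(0)+\psi'(0)\xi+\Psi_+-\Psi_-,\qquad\Psi_\pm(\xi):=\int_0^\xi(\xi-y)(\psi'')_\pm(y)\,dy .
\end{equation}
Here $\Psi_\pm\in\Fc$ are convex and nonnegative, and $|\Psi_\pm'|\le\|\psi''\|_{L^1}$. Hence $\dv V^\psi$ is always a locally finite measure.

We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\chi_L:=\chi(\cdot/L)$. For $\psi\in\Fc$, the function $\psi(1-\chi_L)$ vanishes on $[-L,L]$. Its first derivative is bounded in $L^\infty$ and its second derivative is bounded in $L^1$, uniformly in $L\ge1$.

By \eqref{sy1} there is a \emph{mass coordinate} $Y$, unique up to a constant, such that
$$Y_x=A\rho,\qquad Y_t=-A\rho u .$$
Locally, $Y_x\in L^\infty_tL^\gamma_x$ and $Y_t\in L^\infty_tL^1_x$. Averaging over intervals of length $\varepsilon$ gives $|Y(t,x)-Y(t',x)|\le C(\varepsilon^{1-1/\gamma}+|t-t'|/\varepsilon)$. So $Y$ has a continuous representative, which we always use. It is nondecreasing in $x$.

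For a compactly supported field $W=(W_0,W_1)\in L^1(\R^2;\R^2)$ we put
$$[W]:=\esup_t\int|W_0|\,dx,\qquad\|W\|_*:=[W]+\|\dv W\|_{\mathcal M}.$$

\begin{lem}\label{inter}
Let $W,Z\in L^1(\R^2;\R^2)$ have compact support.

{\rm(i)} If $W_0\ge0$ and $\dv W\le G$ with $0\le G\in L^1$, then $\|W\|_*\le3\|G\|_{L^1}$.

{\rm(ii)} If $\|W\|_*$ and $\|Z\|_*$ are finite, the mollified fields satisfy
\begin{equation}\label{bil}
\Big|\int\det(W^\varepsilon,Z^\varepsilon)\Big|\le[W]\,\|\dv Z\|_{\mathcal M}+[Z]\,\|\dv W\|_{\mathcal M}\le\|W\|_*\|Z\|_* .
\end{equation}
If $W,Z\in L^2$, the same bound holds for $\int\det(W,Z)$.
\end{lem}

\begin{proof}
(i) The distribution $G-\dv W$ is a nonnegative measure of mass $\|G\|_{L^1}$, whence $\|\dv W\|_{\mathcal M}\le2\|G\|_{L^1}$. Testing with functions of $t$ alone gives $[W]\le\|G\|_{L^1}$.

(ii) For smooth fields, the time derivative of $\frac12\iint\operatorname{sgn}(x-y)W_0(t,x)Z_0(t,y)\,dx\,dy$ equals
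$$-\int\det(W,Z)\,dx+\frac12\iint\operatorname{sgn}(x-y)\big(\dv W(x)\,Z_0(y)+W_0(x)\dv Z(y)\big)\,dx\,dy .$$
Integrate in $t$, and note that mollification does not increase the norms involved.
\end{proof}

We shall also cut fields at a final time. If $W_0\ge0$ and $\dv W\le G$ for $t<t_1$, then $\dv(\one_{\{t<t_1\}}W)\le\one_{\{t<t_1\}}G$. This follows by approximating the indicator function with nonincreasing functions of $t$.

\begin{lem}\label{integ}
Every finite energy entropy solution satisfies $\rho\in L^{\gamma+1}_{loc}$ and $\rho u\in L_{loc}^{(\gamma+1)/\gamma}$. Moreover, let $Q=(t_0,t_1)\times(a,b)$ have compact closure in $(0,T)\times I$, and let $Q'=(t_0',t_1)\times(a',b')$ with $t_0<t_0'<t_1$ and $a<a'<b'<b$. Set
\begin{equation}\label{E}
E:=\esup_{t_0<t<t_1}\int_a^bA\rho N^2\,dx .
\end{equation}
Then
\begin{equation}\label{tail}
\int_{Q'\cap\{N>K\}}\rho^{\gamma+1}\le C\,E^2K^{-2},\qquad\forall K\ge1 .
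\end{equation}
Here $C$ depends only on $\gamma$ and on upper bounds for $t_1-t_0$, for the reciprocals of the margins $t_0'-t_0$, $a'-a$, $b-b'$, and for $A$, $1/A$, $|A'|$, $|f|$ on $Q$.
\end{lem}

\begin{proof}
Let $0\le\zeta\in C_c^\infty$. The matrix with rows $\zeta V^1$ and $\zeta V^\xi$ is symmetric and positive semidefinite, with determinant $\zeta^2A^2\rho p$. Its mollifications are positive semidefinite as well. Hence \eqref{bil} and Fatou's lemma give $\rho\in L^{\gamma+1}_{loc}$.

If $\psi$ has compact support, then $|u|\le r+C$ wherever $V^\psi\neq0$. Therefore
\begin{equation}\label{comp}
|\eta^\psi|\le C\rho\in L^{\gamma+1}_{loc},\qquad|q^\psi|\le C\rho(1+r)\in L^2_{loc}\qquad(\psi\in C_c^2).
\end{equation}

Now let $\zeta$ be $\one_{\{t<t_1\}}$ times a smooth cut-off which equals $1$ on $Q'$ and vanishes near $t=t_0$, $x=a$ and $x=b$. Suppose that $\Psi\in\Fc$ is convex, vanishes on $[-L,L]$ with $L\ge1/4$, and satisfies $|\Psi'|\le1$. Then $|V^\Psi|+|S^\Psi|\le C\rho N^2\one_{\{N>L\}}$ in $Q$. By \eqref{ei}, Lemma~\ref{inter}(i) and \eqref{dec}, every $\psi\in\Fc$ vanishing on $[-L,L]$ therefore satisfies
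\begin{equation}\label{tv}
\|\dv(\zeta V^\psi)\|_{\mathcal M}\le C\|\psi''\|_{L^1}\int_{Q\cap\{N>L\}}\rho N^2 .
\end{equation}

Take $\varphi=\varphi_0(\cdot/K)$, where $\varphi_0\ge0$ is smooth, equals $1$ for $\frac12\le|\xi|\le2$, and is supported in $\frac14\le|\xi|\le4$. By \eqref{tv} and the definition of $\eta^\psi$,
\begin{align*}
&[\zeta V^\varphi]\le CE/K^2,&&\|\dv(\zeta V^\varphi)\|_{\mathcal M}\le CE/K,\\
&[\zeta V^{\xi\varphi}]\le CE/K,&&\|\dv(\zeta V^{\xi\varphi})\|_{\mathcal M}\le CE .
\end{align*}
Both fields are in $L^2$ by \eqref{comp}, so the integral of their determinant is at most $CE^2/K^2$. By \eqref{det} this determinant is nonnegative. If $K<N\le2K$, then $\varphi(\xi)=1$ for all $s>\frac12$ (when $u\ge0$) or for all $s<-\frac12$ (when $u<0$). So the determinant is at least $c\rho^{\gamma+1}$ on $Q'\cap\{K<N\le2K\}$. Summing over $K,2K,4K,\dots$ gives \eqref{tail}.

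Finally, let $e:=(\gamma+1)/\gamma<2$. We have $|\rho u|^e\le\rho(1+u^2)$ where $\rho\le1$, and $|\rho u|^e\le\rho^{\gamma+1}N^e$ where $\rho\ge1$. The last function is locally integrable by \eqref{tail}.
\end{proof}

The next lemma allows us to use cut-off functions of the mass coordinate. It requires a proof because $\rho q^\psi$ and $\rho u\eta^\psi$ are not known to be integrable separately.

\begin{lem}\label{chain}
For every $h\in C^1(\R)$ and $\psi\in\Fc$,
\begin{equation}\label{cr}
\dv\big(h(Y)V^\psi\big)=h(Y)\dv V^\psi+\theta h'(Y)A^2\rho^2r\av{s\psi}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\psi$ has compact support. The mollifications $Y^\varepsilon$ converge to $Y$ locally uniformly. By Lemma~\ref{integ}, $Y^\varepsilon_t\to Y_t$ in $L^{(\gamma+1)/\gamma}_{loc}$ and $Y^\varepsilon_x\to Y_x$ in $L^2_{loc}$. By \eqref{comp} we can pass to the limit in the product rule for $h(Y^\varepsilon)V^\psi$. Since $V^\psi\cdot\nabla Y=A^2\rho(q^\psi-u\eta^\psi)$, \eqref{flux} gives \eqref{cr}.

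In general, apply this to $\psi\chi_L$ and let $L\to\infty$. For $\psi_L:=\psi(1-\chi_L)$ we have $V^{\psi_L}\to0$ in $L^1_{loc}$. By \eqref{tv}, $\dv V^{\psi_L}\to0$ in total variation on compact sets. By \eqref{flux}, $\rho^2r|\av{s\psi_L}|\le C\rho^{\gamma+1}\one_{\{N>L\}}$, which tends to zero in $L^1_{loc}$.
\end{proof}

\subsection{The pointwise estimate}\label{point}

Here is the main result.

\begin{thm}\label{main}
Let $(\rho,u)$ be a finite energy entropy solution, and let $Q=(t_0,t_1)\times(a,b)$ have compact closure in $(0,T)\times I$. Put $\ell:=b-a$. Let $a<a'<b'<b$ and $\Gamma$ satisfy
$$\min\{a'-a,\,b-b'\}\ge\ell/\Gamma,\qquad\ell|A'|\le\Gamma A\quad\mbox{in }(a,b).$$
With $E$ as in \eqref{E}, set $y_*:=\max_{t_0\le t\le t_1}Y(t,a')$ and
$$\Lambda(t):=\frac{\ell}{t-t_0}+\big(\ell\|f\|_{L^\infty(Q)}\big)^{1/2}+\Big(\frac{E}{\ell A(a')}\Big)^{\theta/\gamma}.$$
There is a constant $C$, depending only on $\gamma$ and $\Gamma$, with the following properties.

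{\rm(a)} For a.e. $(t,x)\in(t_0,t_1)\times(a',b')$ such that $Y(t,x)>y_*$,
\begin{equation}\label{mainest}
u+\rho^\theta\le C\Lambda(t)+C\Big(\frac{E}{Y(t,x)-y_*}\Big)^{1/2}.
\end{equation}

{\rm(b)} If $\rho=0$ a.e. in $(t_0,t_1)\times(a,a')$, then $u+\rho^\theta\le C\Lambda(t)$ a.e. in $(t_0,t_1)\times(a',b')$.
\end{thm}

By reflection, $\rho^\theta-u$ obeys the same bounds in terms of the mass lying to the right.

The theorem will follow by scaling from two propositions, stated under this normalization.
\begin{description}
\item[(N)] $Q=(0,5)\times(0,1)$, and the solution is defined in a neighbourhood of $\overline Q$. Moreover $1/\Gamma\le a'<b'\le1-1/\Gamma$ and $A(a')=1$, and in $Q$ we have $|A'|\le\Gamma A$ and $|f|\le1$. Finally, one of the following holds:

(a) $Y(t,a')\le0$ for $0\le t\le5$. In this case $m>0$ is given and $\mu:=\min\{1,m\}$.

(b) $\rho=0$ a.e. in $(0,5)\times(0,a')$. In this case $\mu:=1$, and all conditions and cut-offs involving $Y$ below are omitted.
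\end{description}
Until the end of this subsection, constants depend only on $\gamma$ and $\Gamma$, unless a further dependence is displayed.

For $j\ge0$ we introduce the levels
$$k_j:=2-2^{-j},\qquad\Delta_j:=\tfrac12(k_{j+1}-k_j)=2^{-j-2},\qquad y_j:=m(1-2^{-j}),\qquad\varepsilon_j:=2^{-j}/\Gamma .$$
We also introduce the tilted time $\sigma(t,x):=\min\{t,4\}-4+2(b'-x)$ and the decreasing sets
$$O_j:=\{(t,x)\in(0,5)\times(a',1):\ Y>y_j,\ \sigma>-\varepsilon_j\}.$$
Since $\sigma<-1$ for $t\le1$ and $x\ge a'$, all the sets $O_j$ lie in $Q':=(1,5)\times(a',b'+\frac1{2\Gamma})$. Estimate \eqref{tail} holds on this rectangle.

Put $w:=u+r-3t$. Where $\rho>0$, define
$$\alpha_j:=\min\Big\{1,\frac{(w-k_j-\Delta_j)_+}{r}\Big\},\qquad H_j:=\rho r\,\alpha_j^{\lambda+2},$$
and let $H_j:=0$ elsewhere. The quantity to be iterated is
$$X_j:=\mu^{-1}\|H_j\|_{L^2(O_{j+1})}.$$

\begin{prop}\label{step}
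Assume {\bf(N)} and $E\le\mu$, and let $\nu:=\min\{1,1/\theta\}$. There are $C,B>1$ such that
\begin{equation}\label{rec}
X_{j+1}\le CB^jX_j\big(R^{\lambda+3}X_j+R^{-\nu}\big),\qquad\forall j\ge0,\quad\forall R\ge1 .
\end{equation}
\end{prop}

\begin{proof}
Fix $j$ and write $\Delta=\Delta_j$, $\alpha=\alpha_j$, $H=H_j$. Choose smooth nondecreasing functions $h,g:\R\to[0,1]$ such that
\beg{align*}
&h=0\mbox{ on }(-\infty,y_{j+1}],&&h=1\mbox{ on }[y_{j+2},\infty),&&h'\le C/(m\Delta),\\
&g=0\mbox{ on }(-\infty,-\varepsilon_{j+1}],&&g=1\mbox{ on }[-\varepsilon_{j+2},\infty),&&g'\le C/\Delta .
\end{align*}
In case (b) take $h\equiv1$. Let $\zeta:=\one_{\{t<5\}}h(Y)g(\sigma)$. For $\psi\in\Fc$ put
$$\tilde\psi(\xi):=\psi(\xi-3t),\qquad W^\psi:=\zeta V^{\tilde\psi}.$$
These fields vanish a.e. in $Q\setminus O_{j+1}$, and we extend them by zero to $\R^2$. Note that $\zeta=1$ on $O_{j+2}$.

\medskip\noindent\emph{Step 1. The localized entropy inequality.}
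Let $\Psi\in\Fc$ be convex, nondecreasing and nonnegative. By \eqref{ei} and Lemma~\ref{chain}, for each $c\in\R$,
$$\dv\big(h(Y)V^{\Psi(\cdot-c)}\big)\le h(Y)S^{\Psi(\cdot-c)}+\theta h'(Y)A^2\rho^2r\av{s\Psi(\xi-c)}.$$
Test this with $\phi(t,x)\,\omega_\varepsilon(c-3t)$, where $\phi\ge0$ and $\omega_\varepsilon$ is a mollifier. Integrate in $c$, integrate by parts in the term containing $\omega_\varepsilon'$, and let $\varepsilon\to0$. Since $\partial_c\eta^{\Psi(\cdot-c)}=-\rho\av{\Psi'(\xi-c)}$, we obtain the same inequality for $\tilde\Psi$, with the additional term $-3h(Y)A\rho\av{\tilde\Psi'}$ on the right.

Next multiply by the Lipschitz function $g(\sigma)$, and cut at $t=5$. For the pair generated by $\tilde\Psi$ we have $\eta\ge0$ and, by \eqref{flux}, $q\ge u\eta$. Hence $\sigma_t\eta+\sigma_xq\le(1-2u)\eta$. We conclude that
\begin{equation}\label{loc}
\dv W^\Psi\le\one_{O_{j+1}}(G_1+G_2+G_3)_+,
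\end{equation}
where
\begin{align*}
&G_1:=\zeta\big(S^{\tilde\Psi}-3A\rho\av{\tilde\Psi'}\big),\\
&G_2:=\theta g(\sigma)h'(Y)A^2\rho^2r\av{s\tilde\Psi},\\
&G_3:=h(Y)g'(\sigma)A(1-2u)\rho\av{\tilde\Psi}.
\end{align*}

\medskip\noindent\emph{Step 2. The size of the right hand side.}
Suppose in addition that $\Psi=0$ on $(-\infty,k_{j+1}]$, that $\Psi''$ is supported in $[k_{j+1},2]$, and that $\Psi'\le1$. Then $G_1,G_2,G_3$ vanish outside $D:=\{w>k_{j+1}\}$. On $D$ we have
\begin{equation}\label{al}
\alpha\ge\min\{1,\Delta/r\},\qquad\av{\tilde\Psi'}\le C\alpha^{\lambda+1},\qquad\av{\tilde\Psi}\le Cr\alpha^{\lambda+2}\ \mbox{ if }\alpha<1 .
\end{equation}
Indeed, if $\alpha<1$, then $\tilde\Psi(\xi)$ vanishes for $s\le1-\alpha$ and never exceeds $r\alpha$, so \eqref{pi} applies. Put $r_0:=\min\{\frac12,\frac1{9\theta\Gamma}\}$.

We start with $G_1$. The average $\av{s\tilde\Psi'}$ vanishes unless $\tilde\Psi'$ is nonconstant on $[u-r,u+r]$, and this forces $-r<u<r+17$. Using also \eqref{flux} and $f\le1$, we get
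$$G_1\le\zeta A\rho\av{\tilde\Psi'}\big(-2+\theta\Gamma r(2r+17)\big).$$
So $G_1\le0$ for $r\le r_0$. For $r>r_0$, \eqref{al} gives
$$G_1\le C\rho r^2\alpha^{\lambda+1}=CHr/\alpha\le C\Delta^{-1}Hr^2 .$$

For $G_2$ we use $\av{s\tilde\Psi}\le r$ if $\alpha=1$, and \eqref{al} if $\alpha<1$. In both cases $\av{s\tilde\Psi}\le Cr\alpha^{\lambda+2}$, whence
$$G_2\le C(\mu\Delta)^{-1}H\rho r .$$

Finally, $G_3>0$ requires $u<\frac12$. Since $u>1-r$ on $D$, we then have $r>\frac12$ and $1-2u<2r$. Moreover $w-k_j-\Delta<r$, so that $\alpha<1$. By \eqref{al},
$$G_3\le C\Delta^{-1}Hr^2\one_{\{r>r_0\}}.$$

Set $P:=(\rho r+r^2\one_{\{r>r_0\}})\one_D$. The Cauchy--Schwarz inequality shows that the integral of the right hand side of \eqref{loc} is at most $CJ$, where
\begin{equation}\label{J}
J:=\Delta^{-1}X_j\|P\|_{L^2(O_{j+1})}.
\end{equation}

To estimate $P$, let $R\ge1$. Where $r\le R$ we have $r^2\one_{\{r>r_0\}}\le CR\rho r$, because $r^2=\rho r\cdot r^{1-1/\theta}$. There we also have $\alpha\ge\Delta/R$ on $D$. Hence $P\le C(R/\Delta)^{\lambda+3}H$ where $r\le R$. Where $r>R$ we use \eqref{tail} and the identity $r^4=\rho^{\gamma+1}r^{2-2/\theta}$. Summing over $K=R,2R,4R,\dots$, we find
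$$\int_{Q'\cap\{r>R\}}(\rho^2r^2+r^4)\le CE^2R^{-2}+C\sum_KK^{2-2/\theta}E^2K^{-2}\le CE^2R^{-2\nu}.$$
Since $E\le\mu$, it follows that
\begin{equation}\label{P}
\|P\|_{L^2(O_{j+1})}\le C\mu\big((R/\Delta)^{\lambda+3}X_j+R^{-\nu}\big).
\end{equation}

\medskip\noindent\emph{Step 3. The interaction estimate.}
Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,k_{j+1}]$ and to $1$ on $[k_{j+1}+\Delta_{j+1},\infty)$, with $|\varphi'|\le C/\Delta$ and $|\varphi''|\le C/\Delta^2$. Let $\psi$ be either $\varphi$ or $\xi\varphi$. Then $\psi''$ is supported in $[k_{j+1},2]$ and $\|\psi''\|_{L^1}\le C/\Delta$. By \eqref{dec}, Step 2 and Lemma~\ref{inter}(i),
$$\|W^\psi\|_*\le CJ/\Delta .$$

These fields need not be in $L^2$, so we truncate them. If $\Psi\in\Fc$ is convex, vanishes on $(-\infty,L]$ with $L\ge1$, and satisfies $\Psi'\le1$, then the right hand side of \eqref{loc} is at most
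$$C(j,m)\,(\rho N^2+\rho^{\gamma+1})\one_{Q'\cap\{N>L\}}.$$
This tends to zero in $L^1$ as $L\to\infty$. By \eqref{dec} and Lemma~\ref{inter}(i) again, $\|W^{\psi(1-\chi_L)}\|_*\to0$. Hence
$$\limsup_{L\to\infty}\|W^{\psi\chi_L}\|_*\le CJ/\Delta .$$

The fields $W^{\varphi\chi_L}$ and $W^{\xi\varphi\chi_L}$ belong to $L^2$, as in \eqref{comp}. Their determinant is nonnegative and is given by \eqref{det}, applied to the shifted function, times $\zeta^2$. Indeed, the shift changes the second field only by a multiple of the first. Lemma~\ref{inter}(ii) and Fatou's lemma now give
$$\int_{O_{j+2}}\rho^2\avv{(\xi-\xi')^2\tilde\varphi(\xi)\tilde\varphi(\xi')}\le C(J/\Delta)^2 .$$
We have $\tilde\varphi(\xi)=1$ for $s>1-\alpha_{j+1}$. By \eqref{pi}, the integrand is therefore at least $cH_{j+1}^2$. Thus $\mu X_{j+1}\le CJ/\Delta$. Together with \eqref{J} and \eqref{P}, this proves \eqref{rec} with $B=2^{\lambda+5}$.
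\end{proof}

\begin{prop}\label{eps}
There is $\delta\in(0,1)$ such that {\bf(N)} and $E\le\delta\mu$ imply
$$u+\rho^\theta\le17\qquad\mbox{a.e. in }\big((4,5)\times(a',b')\big)\cap\{Y>m\}.$$
\end{prop}

\begin{proof}
Since $H_0\le\rho r\one_{\{N>1\}}$, estimate \eqref{tail} gives $X_0\le CE/\mu\le C\delta$. If $0<X_j\le1$, take $R=X_j^{-1/(\lambda+3+\nu)}$ in \eqref{rec}. This gives
$$X_{j+1}\le2CB^jX_j^{1+\beta},\qquad\beta:=\frac{\nu}{\lambda+3+\nu}>0,$$
and the same inequality is obvious if $X_j=0$. Choose $\delta$ so small that $X_0\le(2C)^{-1/\beta}B^{-1/\beta^2}$. By induction, $X_j\le B^{-j/\beta}X_0\to0$.

The set in the statement is contained in every $O_j$. Where $\rho>0$ we have, for every $j$,
$$H_j\ge\rho r\min\{1,(w-2)_+/r\}^{\lambda+2}.$$
Hence $w\le2$ a.e. in that set, that is, $u+r\le2+3t\le17$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t_*\in(t_0,t_1)$ and $m>0$, and put $\kappa:=C_0(\Lambda(t_*)+(E/m)^{1/2})$ with $C_0\ge5$. The interval $(t_*-5\ell/\kappa,t_*)$ is contained in $(t_0,t_1)$. We map $(t_*-5\ell/\kappa,t_*)\times(a,b)$ affinely onto $(0,5)\times(0,1)$, and we replace
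$$u,\ \rho,\ f,\ A,\ Y\qquad\mbox{by}\qquad\frac u\kappa,\ \ \frac{\rho}{\kappa^{1/\theta}},\ \ \frac{\ell f}{\kappa^2},\ \ \frac{A}{A(a')},\ \ \frac{Y-y_*}{\ell A(a')\kappa^{1/\theta}}.$$
The result is a finite energy entropy solution satisfying {\bf(N)}(a). Its energy $\hat E$ and its mass parameter $\hat m$ satisfy
$$\hat E\le\frac{E}{\ell A(a')\kappa^{\gamma/\theta}},\qquad\frac{\hat E}{\hat m}\le\frac{E}{m\kappa^2}.$$
Both quantities are at most $\delta$ if $C_0=C_0(\gamma,\Gamma)$ is large. By Proposition~\ref{eps}, $u+\rho^\theta\le17\kappa$ a.e. in the part of $(t_*-\ell/\kappa,t_*)\times(a',b')$ where $Y-y_*>m$.

Let $t_*$ and $m$ range over the rationals. Given $(t,x)$ with $Y(t,x)>y_*$, choose $m$ between $\frac12(Y(t,x)-y_*)$ and $Y(t,x)-y_*$, and then $t_*>t$ close enough to $t$. This proves (a). Part (b) follows in the same way from {\bf(N)}(b), with $\kappa:=C_0\Lambda(t_*)$.
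\end{proof}

\begin{oss}\label{puff}
Some assumption on the mass is necessary. Take a nontrivial bounded plane entropy solution with compact support in $x$. By scaling and Galilean invariance, it can be made to cross $I=(0,1)$ in an arbitrarily short time, with arbitrarily large speed and arbitrarily small energy. Place such crossings in disjoint time intervals accumulating at some $t_*$, with summable energies. The result is a finite energy entropy solution in $I$ which is unbounded near every point of $\{t_*\}\times I$.
\end{oss}

\subsection{The singular set}\label{singset}

We call $(t,x)$ \emph{regular} if $|u|+\rho^\theta$ is essentially bounded in a neighbourhood of it. Write $I=(i_-,i_+)$. The following assumption says that some gas is present and that no mass crosses the ends of $I$.
\begin{description}
\item[(M)] The limits $Y_\pm:=\lim_{x\to i_\pm}Y(t,x)\in[-\infty,\infty]$ do not depend on $t$, and $Y_-<Y_+$.
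\end{description}
The \emph{edges} of the gas at time $t$ are
$$x_-(t):=\inf\{x:Y(t,x)>Y_-\},\qquad x_+(t):=\sup\{x:Y(t,x)<Y_+\}.$$
They satisfy $i_-\le x_-(t)<x_+(t)\le i_+$. Vacuum is allowed between them.

\begin{thm}\label{sing}
Let $(\rho,u)$ be a finite energy entropy solution satisfying {\bf(M)}.

{\rm(i)} Every point $(t,x)$ with $x_-(t)<x<x_+(t)$ is regular.

{\rm(ii)} The functions $x_\pm$ are right continuous, so they have at most countably many discontinuities. If both are continuous at $t$, then every point of $\{t\}\times I$ is regular.
\end{thm}

\begin{proof}
Let $x>x_-(t)$. There is $a'\in I$, $a'<x$, such that $Y(t,a')<Y(t,x)$. Since $Y$ is continuous, we can choose $(t_0,t_1)\ni t$ so short that $Y-y_*$ is bounded below by a positive constant near $(t,x)$. By Theorem~\ref{main}(a), $u+\rho^\theta$ is bounded above near $(t,x)$. By reflection, $\rho^\theta-u$ is bounded above near every point with $x<x_+(t)$. This proves (i).

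For (ii) it suffices to consider $x_-$. We may assume that $Y_-$ is finite, since otherwise $x_-\equiv i_-$. The continuity of $Y$ implies that $x_-$ is upper semicontinuous. Let $i_-<x<x_-(t)$. Then $x<x_+(t)$, so $u\ge-C$ near $(t,x)$. This means that $Y_t\le CY_x$ there. Hence, for small $\tau>0$,
$$Y(t+\tau,x-C\tau)\le Y(t,x)=Y_-,$$
that is, $x_-(t+\tau)\ge x-C\tau$. So $x_-$ is right continuous. A right continuous function has at most countably many discontinuities.

Finally, suppose that $x_-$ is continuous at $t$, and let $i_-<x\le x_-(t)$. Choose $i_-<a<a'<x$. Then $\rho=0$ a.e. in $(t_0,t_1)\times(a,a')$ for a short interval $(t_0,t_1)\ni t$. By Theorem~\ref{main}(b), $u+\rho^\theta$ is bounded above near $(t,x)$. So is $\rho^\theta-u$, because $x<x_+(t)$. The points with $x\ge x_+(t)$ are treated by reflection.
\end{proof}

\begin{oss}
Near a regular point, every convex $\psi\in C^2(\R)$ coincides on the relevant range with a convex element of $\Fc$. So all the weak entropy inequalities hold on the regular set, including the local energy inequality, although the latter was not assumed.
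\end{oss}

\section{The case of plane and spherically symmetric flows}\label{sph}

We first take $A=x^{d-1}$ and $I=(0,\infty)$, with $d\ge2$. The pair $(\rho,u)$ represents the density $\rho(t,|y|)$ and the velocity $u(t,|y|)\,y/|y|$ in $\R^d$. This is the setting of the existence theorems for spherical flows in \cite{LW,CP2,CS}.

\begin{cor}\label{radial}
Let $(\rho,u)$ be a spherically symmetric finite energy entropy solution which is not identically vacuum. Assume that its total mass and total energy are bounded locally in time, and that the continuity equation holds in $\mathcal D'((0,T)\times\R^d)$. Then, for all $t\in(0,T)$ outside a countable set, density and velocity are bounded in a space-time neighbourhood of every point $(t,y)$ with $y\ne0$. At the remaining times the same is true for $x_-(t)<|y|<x_+(t)$.
\end{cor}

\begin{proof}
Since the continuity equation holds across the centre, we can take $Y(t,x)=\int_0^xA\rho$. H\"older's inequality gives $Y\le Cx^{d(1-1/\gamma)}$ locally uniformly in time, so $Y_-=0$. Moreover $A\rho u\in L^\infty_{loc}((0,T);L^1(I))$, and therefore
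$$\Big|\int_x^{x+1}\big(Y(t,z)-Y(t',z)\big)dz\Big|\le\int_{t'}^t\int_x^{x+1}A\rho|u|\to0\qquad\mbox{as }x\to\infty .$$
So $Y_+$ is a positive constant, {\bf(M)} holds, and Theorem~\ref{sing} applies.
\end{proof}

The centre must be excluded, because of the implosions of \cite{MRRS}. The corollary shows that any continuation of such a flow within this class is bounded away from the centre, with the stated exception at the edges of the gas.

We now turn to flows which approach a state of rest $(\bar\rho,0)$, $\bar\rho>0$, at infinity. Here $f=0$, and $d=1$ stands for plane flows on $I=\R$. The relative energy density is
$$e:=\frac12\rho u^2+\frac{p(\rho)-p(\bar\rho)-p'(\bar\rho)(\rho-\bar\rho)}{\gamma-1}.$$

\begin{thm}\label{diss}
Let $d\ge1$, and let $(\rho,u)$ be a finite energy entropy solution such that $\int_IAe\,dx\le E_0$ for a.e. $t$, where $E_0>0$. Put $R_0:=(E_0/\bar\rho^{\,\gamma})^{1/d}$. There is $C=C(\gamma,d)$ such that
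\begin{equation}\label{dissest}
|u|+\rho^\theta\le C\Big(\bar\rho^{\,\theta}+\frac{R_0}{t}\Big)
\end{equation}
a.e. in $(0,T)\times\R$ if $d=1$, and a.e. in $(0,T)\times(CR_0,\infty)$ if $d\ge2$.
\end{thm}

\begin{proof}
By scaling we may assume that $\bar\rho=E_0=1$. Then $|\rho-1|\le\frac12+Ce$ and $\rho N^2\le C(1+e)$.

Let $\ell_0\ge1$ and $n\in\mathbb N$ be constants to be chosen. Take any $x_0\in\R$ if $d=1$, and $x_0\ge4n\ell_0$ if $d\ge2$. On $(a,b):=(x_0-2n\ell_0,x_0+2n\ell_0)$ the function $A$ is comparable to $A_0:=A(x_0)\ge1$, within a factor $2^{d-1}$. If $\ell_0=\ell_0(\gamma,d)$ is large, then on each subinterval of length $\ell_0$ and for a.e. $t$,
$$cA_0\ell_0\le\int A\rho\le CA_0\ell_0,\qquad\int A\rho N^2\le CA_0\ell_0,$$
with $c$ and $C$ independent of $n$. Averaging $Y_t=-A\rho u$ over such a subinterval, we get
$$|Y(t,x)-Y(t',x)|\le C_1A_0\ell_0\qquad\mbox{for }|t-t'|\le1,\ x\in(a,b),$$
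with $C_1$ independent of $n$.

Fix $n\ge2$ such that $c(n-1)\ge C_1+1$, and put $a':=x_0-n\ell_0$, $b':=x_0+n\ell_0$. If $t_1-t_0\le1$, then $Y-y_*\ge A_0\ell_0$ for $|x-x_0|<\ell_0$ and $t_0<t<t_1$. Also $E\le CA_0\ell_0$. Theorem~\ref{main}(a) gives $u+\rho^\theta\le C(1+(t-t_0)^{-1})$ there, and by reflection the same bound holds for $\rho^\theta-u$. We conclude by choosing $t-t_0$ comparable to $\min\{t,1\}$.
\end{proof}

\begin{oss}
For $d=1$ the term $R_0/t$ is optimal as $t\to0$. To see this, open a vacuum gap of length comparable to $R_0$ in the state $(\bar\rho,0)$. Its edges advance by rarefaction waves, with speed of order $\bar\rho^{\,\theta}$. One of the crossings of Remark~\ref{puff} can travel inside the gap up to a time $t\ll R_0/\bar\rho^{\,\theta}$, with speed comparable to $R_0/t$ and negligible energy.
\end{oss}

\section{The trajectory attractor for a closed duct}\label{duct}

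Let $A$ be positive, Lipschitz continuous and $1$-periodic on $I=\R$, and let $f=0$. Given $M,E_0>0$, we denote by $\mathcal K^+$ the set of all pairs $U=(\rho,\rho u)$ such that $(\rho,u)$ is a finite energy entropy solution on $(0,\infty)\times\R$, is $1$-periodic in $x$, and satisfies
$$\int_0^1A\rho\,dx=M,\qquad\int_0^1A\Big(\frac12\rho u^2+\frac{p(\rho)}{\gamma-1}\Big)dx\le E_0,\qquad\mbox{for a.e. }t>0 .$$
We assume that $\mathcal K^+$ is not empty. Let $\Theta^+_{loc}$ be the topology of convergence in $L^1((0,\tau)\times(0,1))^2$ for every $\tau>0$. The translations $\mathcal T(t)U:=U(t+\cdot)$ are continuous in $\Theta^+_{loc}$ and map $\mathcal K^+$ into itself. As in \cite{CV,FR}, the \emph{trajectory attractor} is the smallest compact set each of whose neighbourhoods contains $\mathcal T(t)\mathcal K^+$ for all large $t$.

We shall use the compactness theorem of \cite{LPT} (for $\gamma\ge3$) and \cite{LPS} (for $1<\gamma<3$), in the following form. Suppose that $|u_n|+\rho_n^\theta$ is uniformly bounded on an open subset of $\R^2$. Suppose also that, for each $\psi\in C^2(\R)$, the distributions $\dv(\eta^\psi,q^\psi)$ associated with $(\rho_n,u_n)$ form a precompact subset of $H^{-1}_{loc}$. Then a subsequence of $(\rho_n,\rho_nu_n)$ converges a.e.

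\begin{thm}\label{attr}
There is $C=C(\gamma,A)$ such that every trajectory in $\mathcal K^+$ satisfies
\begin{equation}\label{ductest}
|u|+\rho^\theta\le C\Big(\frac1t+E_0^{\theta/\gamma}+\Big(\frac{E_0}{M}\Big)^{1/2}\Big)\qquad\mbox{a.e. in }(0,\infty)\times\R .
\end{equation}
The semigroup $\{\mathcal T(t)\}$ has a trajectory attractor $\mathcal A\subset\mathcal K^+$. This set is strictly invariant and bounded in $L^\infty$. It attracts $\mathcal K^+$ in $L^s((0,\tau)\times(0,1))^2$ for all $s<\infty$ and $\tau>0$.
\end{thm}

\begin{proof}
We have $Y(t,x+1)=Y(t,x)+M$. Averaging $Y_t=-A\rho u$ over a period gives
$$|Y(t,x)-Y(t',x)|\le2M+(2ME_0)^{1/2}|t-t'|.$$
This is at most $3M$ if $|t-t'|\le\tau_0:=(M/(2E_0))^{1/2}$. Apply Theorem~\ref{main}(a) with $(a,b)=(-6,6)$, $(a',b')=(-5,5)$ and $t_1-t_0\le\tau_0$. Then $E\le CE_0$, and $Y-y_*\ge M$ for $|x|<1$. Choosing $t-t_0$ comparable to $\min\{t,\tau_0\}$ and using the reflection, we obtain \eqref{ductest}.

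Let $R_1$ be the right hand side of \eqref{ductest} at $t=1$, and let
$$\mathcal P:=\{U\in\mathcal K^+:\ |u|+\rho^\theta\le R_1\mbox{ a.e.}\}.$$
Then $\mathcal T(t)\mathcal K^+\subset\mathcal P$ for $t\ge1$, and $\mathcal T(t)\mathcal P\subset\mathcal P$ for $t\ge0$.

We claim that $\mathcal P$ is compact. On $\mathcal P$ the fields $V^\psi$ and the sources $S^\psi$ are uniformly bounded. By \eqref{ei} and \eqref{dec}, the measures $\dv V^\psi$ are locally uniformly bounded. So are the measures $\dv(\eta^\psi,q^\psi)$, since $1/A$ is Lipschitz continuous. The latter are also bounded in $W^{-1,\infty}$, hence precompact in $H^{-1}_{loc}$ by Murat's lemma \cite{Mu}. The compactness theorem shows that $\mathcal P$ is precompact in $\Theta^+_{loc}$. On the compact range of $\mathcal P$, the quantities $\eta^\psi$, $q^\psi$, $S^\psi$ and the energy density depend continuously on $(\rho,\rho u)$. So \eqref{ei} and the conditions on mass and energy pass to the limit, and $\mathcal P$ is closed.

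The compact sets $\mathcal T(t)\mathcal P$ decrease with $t$. Their intersection $\mathcal A$ is therefore nonempty and compact, and each of its neighbourhoods contains $\mathcal T(t)\mathcal P$ for large $t$. By compactness and continuity, $\mathcal T(t)\mathcal A=\mathcal A$. Since $\mathcal A\subset\mathcal K^+$ is strictly invariant, it lies in every compact attracting set. Finally, attraction in $L^s$ follows from attraction in $L^1$ and the uniform bound on $\mathcal P$.
\end{proof}

\begin{oss}
As in \cite{FR}, the closedness of the whole trajectory space is not needed. Only the absorbing set $\mathcal P$ is shown to be closed. The attractor is in general not a single point, since it contains every Lipschitz continuous steady circulating flow of mass $M$ and energy at most $E_0$.
\end{oss}

\end{document}
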